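\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cG{{\mathcal G}}
\newcommand\cB{{\mathcal B}}
\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}
\newcommand\mm{{\mathbf m}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Concentration inequalities for hyperbolic flows and partially hyperbolic systems.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove concentration inequalities for dynamical systems with a neutral direction. For partially hyperbolic diffeomorphisms whose center grows at most polynomially, Gaussian concentration turns out to be equivalent to superpolynomial decay of correlations. It therefore holds for all ergodic automorphisms of tori and nilmanifolds, and for geodesic flows in negative curvature. For nonuniformly hyperbolic flows with exponential or stretched exponential return times we obtain, under a non-lattice condition, the same optimal inequalities as for maps. This covers the finite horizon Lorentz gas.
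\end{abstract}

\noindent{\it MSC2020 subject classifications:} 37A25; 37A50; 37D30; 60E15. \\
\noindent{\it Keywords:} Concentration inequalities, Hyperbolic flows, Partial hyperbolicity, Toral automorphisms, Lorentz gas.

\section{Introduction}

Let $T$ be a map of a bounded Polish metric space $(X,d)$, with an invariant probability measure $\nu$. A function $K\colon X^n\to\R$ is separately H\"older of order $\eta\in(0,1]$, with constants $L=(L_0,\dots,L_{n-1})$, if
\[
|K(x_0,\dots,x_{n-1})-K(x_0',\dots,x_{n-1}')|\le\sum_i L_i\,d(x_i,x_i')^\eta .
\]
We study the fluctuations of $K_T(x)=K(x,Tx,\dots,T^{n-1}x)$. We say that $(T,\nu)$ has \emph{Gaussian concentration} if for every $\eta$ there is $\kappa>0$ such that, for all $n$, $K$ and $t>0$,
\begin{equation}\label{G}
\nu\big(|K_T-\nu(K_T)|\ge t\big)\le 2\exp\Big(-\frac{t^2}{\kappa\|L\|_2^2}\Big).
\end{equation}
We say that it has \emph{concentration of order} $\gamma\in(0,1)$ if, with the same quantifiers,
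\begin{equation}\label{Cg}
\nu\big(|K_T-\nu(K_T)|\ge t\big)\le 2\exp\Big(-\frac{t^2}{\kappa(\|L\|_2^2+\|L\|_\infty^\gamma t^{2-\gamma})}\Big).
\end{equation}
Such bounds apply to Birkhoff sums, but also to nonlinear quantities such as the Kantorovich distance from the empirical measure to $\nu$; see \cite{CG12}.

For maps that are hyperbolic in every direction the picture is rather complete. Inequality \eqref{G} was proved for expanding interval maps by Collet, Mart\'{\i}nez and Schmitt \cite{CMS}, and for Young towers with exponential tails by Chazottes and Gou\"ezel \cite{CG12}. Polynomial tails are treated in \cite{CG12,GM14}. Cuny, Dedecker and Merlev\`ede \cite{CDM} obtained a bound of the form \eqref{Cg} for nonuniformly expanding maps with stretched exponential tails.

Much less is known in the presence of a neutral direction, and in particular for flows. There are many results on sums (see for instance \cite{Do04,MN08,DMP,KiM}). For general $K$, the partially hyperbolic case is among the open questions of the survey \cite{Ch}. To our knowledge, even the bound ${\rm Var}(K_T)\le C\|L\|_2^2$ was not available for the time-one map of a geodesic flow, or for a nonhyperbolic automorphism of the torus.

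The obstacle is the following. The usual proofs, like those of \cite{Mar,Rio} for random processes, require that a change in the past displace the whole future by a bounded total amount. A displacement in a neutral direction, however, persists forever. For a nonhyperbolic toral automorphism, a typical pair of unstable discs does not contain a single pair of forward asymptotic points. For a suspension flow, changing one return time shifts the rest of the orbit, so concentration for the Poincar\'e map does not pass to the flow.

In this paper we prove the following.
\begin{itemize}
\item For a volume preserving partially hyperbolic diffeomorphism whose center grows at most polynomially, \eqref{G} holds \emph{if and only if} correlations of H\"older functions decay faster than any power (Theorem \ref{PH}). As a consequence, the defect in Ruelle's entropy inequality controls the Ornstein distance to the volume.
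\item For nonuniformly hyperbolic flows satisfying a non-lattice condition, exponential return times give \eqref{G}, and stretched exponential return times give \eqref{Cg} (Theorem \ref{flow}). In particular \eqref{G} holds for the finite horizon Lorentz gas in continuous time.
\end{itemize}

Both results rest on a probabilistic criterion, stated in Section \ref{Sec:crit}, in which a change in the past may displace the next $N$ steps by a total amount $N^\beta$, with $\beta<1/2$. The idea is to replace the future by independent stationary blocks of dyadic lengths. Each block then has to be matched over a finite horizon only, and the errors made at a given scale form a martingale. Sections \ref{Sec:PH} and \ref{Sec:flows} contain the dynamical statements. Section \ref{Sec:ex} gives an example showing that the order $\gamma$ is optimal. The proofs are collected in Section \ref{Sec:proofs}.

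\section{A mixing condition for concentration}\label{Sec:crit}

Let $\mu$ be a shift invariant probability measure on $X^{\mathbb N}$, with marginals $\mu_N$ on $X^N$. On some probability space, consider an $X$-valued process $(Z_i)_{i\ge0}$, a filtration $(\cG_j)_{j\ge0}$, and integer random times $0=t_0<t_1<\cdots$ such that $t_j$ is $\cG_j$-measurable. Put $h_j=t_j-t_{j-1}$. We assume that there are constants $\gamma\in(0,1]$, $\theta\in(0,1)$, $\beta\in(0,1/2)$ and $c,C>0$ such that the following holds almost surely.
\begin{itemize}
\item[(A1)] $\E(\exp(c h_j^\gamma)|\cG_{j-1})\le C$ for all $j\ge1$.
\item[(A2)] There are $\cG_j$-measurable variables $Z_i^j$ such that, for $l\le j$, one has $d(Z_i,Z_i^j)\le C\theta^{j-l}$ on $\{i<t_l\}$.
\item[(A3)] Let $j\ge0$, $N\ge1$ and $g=\lceil N^\beta\rceil$. Simultaneously for all separately Lipschitz functions $K$ on $X^N$,
\[
\big|\E\big(K(Z_{t_j+g},\dots,Z_{t_j+g+N-1})\big|\cG_j\big)-\mu_N(K)\big|\le CN^{\beta-1}\sum_iL_i .
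\]
\end{itemize}
In (A3) we use regular conditional distributions. The process $(Z_i)$ need not have law $\mu$.

\begin{Theorem}\label{crit}
Assume {\rm(A1)--(A3)}. There is $C'>0$ such that, for all $n$, all separately Lipschitz $K$ on $X^n$ and all $p\ge1$,
\begin{equation}\label{mom}
\|K-\mu_n(K)\|_{{\mathbb L}^p(\mu_n)}\le C'\big(\sqrt p\,\|L\|_2+p^{1/\gamma}\|L\|_\infty\big).
\end{equation}
If $\gamma=1$, the second term can be omitted.
\end{Theorem}

We shall use this theorem with the distance $d^\eta$, and with $\mu$ the law of $(T^ix)_{i\ge0}$ under $\nu$. Markov's inequality then gives \eqref{Cg} if $\gamma<1$, and \eqref{G} if $\gamma=1$.

\begin{Remark}
For sums of bounded stationary variables, Peligrad, Utev and Wu \cite{PUW} proved a Hoeffding inequality under the condition $\sum_N N^{-3/2}\|\E(S_N|\cG_0)\|_\infty<\infty$, by a dyadic induction. Theorem \ref{crit} may be seen as a nonlinear counterpart of their result, and the dyadic scheme is borrowed from there.
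\end{Remark}

\section{Concentration inequalities for partially hyperbolic systems}\label{Sec:PH}

Let $T$ be a $C^2$ diffeomorphism of a closed Riemannian manifold $X$. We assume that, for some $\lambda>1$ and $a,c,C>0$:
\begin{itemize}
\item[(P1)] The tangent bundle has a continuous invariant splitting $E^u\oplus E^{cs}$, with $E^u\ne0$, such that
\[
\|DT^{-n}|_{E^u}\|\le C\lambda^{-n},\qquad \|DT^n|_{E^{cs}}\|\le Cn^a\qquad(n\ge1).
\]
\item[(P2)] The invariant measure $\nu$ has absolutely continuous conditional measures on unstable leaves, and $\nu(B(x,r))\ge cr^a$ for all $x\in X$ and $r\le1$.
\end{itemize}
Any invariant smooth volume satisfies (P2). We do not assume that $E^{cs}$ is integrable.

\begin{Theorem}\label{PH}
Under {\rm(P1)} and {\rm(P2)}, the following are equivalent.
\begin{enumerate}
\item[a)] For every $B>0$ there is $C>0$ such that, for all Lipschitz $\varphi,\psi$ and all $n\ge1$,
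\[
|{\rm cov}_\nu(\varphi,\psi\circ T^n)|\le Cn^{-B}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}.
\]
\item[b)] $(T,\nu)$ has Gaussian concentration.
\item[c)] For every $\eta$, inequality \eqref{G} holds for functions of the form $K=\sum_i\psi_i(x_i)$.
\end{enumerate}
\end{Theorem}

\begin{Remark}\label{moll}
By mollification, a) is unchanged if the Lipschitz norm is replaced by any fixed H\"older or $C^k$ norm. It is stronger than rapid mixing in the sense of \cite{Do98}, where $k$ may grow with $B$.
\end{Remark}

The following systems satisfy (P1) and (P2), and they mix exponentially fast by the references given.

\begin{Corollary}\label{list}
Gaussian concentration holds for:
\begin{enumerate}
\item ergodic automorphisms of tori \cite{Lind} and of compact nilmanifolds \cite{GS}, with Haar measure;
\item translations $x\mapsto gx$ of $G/\Gamma$, with Haar measure, where $G$ is a connected simple Lie group with finite center, $\Gamma$ is a cocompact lattice, and ${\rm Ad}(g)$ has spectral radius larger than $1$ \cite{KM};
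\item time-one maps of $C^4$ contact Anosov flows, with the contact volume \cite{Liv}, hence of geodesic flows of closed negatively curved manifolds;
\item time-one maps of topologically mixing $C^\infty$ Anosov flows in dimension three, with the SRB measure \cite{TZ}.
\end{enumerate}
\end{Corollary}

Put $J^u=|\det DT|_{E^u}|$. For an invariant probability measure $\nu'$, let $h(\nu')$ be its entropy. Let $\bar d_\eta(\nu',\nu)$ be the infimum of $\int d(x,y)^\eta$ over all joinings of $\nu'$ and $\nu$. This is the metric version of Ornstein's distance.

\begin{Corollary}\label{entropy}
Assume {\rm(P1)}, {\rm(P2)} and {\rm a)}. For every $\eta$ there is $C>0$ such that every invariant probability measure $\nu'$ satisfies
\[
\bar d_\eta(\nu',\nu)^2\le C\Big(\int\log J^u\,d\nu'-h(\nu')\Big).
\]
\end{Corollary}

In items 1 and 2 above, the right-hand side is $C(h_{\rm top}(T)-h(\nu'))$. For symbolic systems, bounds of this type go back to \cite{Mar,Kad}; see \cite{CK,Max} for recent work. For single test functions on homogeneous spaces, see \cite{KiM}.

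\section{Concentration inequalities for nonuniformly hyperbolic flows}\label{Sec:flows}

Let $(\phi_t)$ be a flow or a semiflow on $X$, preserving $\nu$, and let $T=\phi_1$. We describe the inducing scheme in symbolic form. Let $\mathcal A$ be a finite or countable alphabet, and let $\sigma$ be the shift on $\Sigma={\mathcal A}^\Z$. We write $\omega=xy$, where $x=\omega^-=(\omega_i)_{i<0}$ is the past and $y=(\omega_i)_{i\ge0}$ is the future. We assume that, for some $\theta\in(0,1)$, some $C>0$ and all $k\ge0$:
\begin{itemize}
\item[(F1)] $\mm$ is a $\sigma$-invariant probability measure. The conditional probabilities $p(a|x)=\mm(\omega_0=a|\omega^-=x)$ are positive, and $|\log p(a|x)-\log p(a|x')|\le C\theta^k$ if $x$ and $x'$ have the same last $k$ letters.
\item[(F2)] The return time $r\colon\Sigma\to\R$ is integrable, $\inf r>0$, and $|r(\omega)-r(\omega')|\le C\theta^k$ if $\omega$ and $\omega'$ agree on $[-k,k]$.
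\item[(F3)] The map $\pi\colon\Sigma\to X$ satisfies $\phi_{r(\omega)}\pi\omega=\pi\sigma\omega$. If $\omega$ and $\omega'$ agree on $[-k,k]$, $0\le u\le r(\omega)$ and $0\le u'\le r(\omega')$, then
\[
d(\phi_u\pi\omega,\phi_{u'}\pi\omega')\le C(\theta^k+|u-u'|).
\]
Moreover $\nu$ is the image under $(\omega,u)\mapsto\phi_u\pi\omega$ of the normalized restriction of $\mm\otimes{\rm Leb}$ to $\{0\le u<r(\omega)\}$.
\end{itemize}
Condition (F1) holds for the natural extension of any Gibbs--Markov map with full branches, such as the induced maps of \cite{Y98,CDM}. Contraction and expansion are required only at returns.

The \emph{temporal distance} associated with two pasts $x,x'$ and two futures $y,y'$ is
\[
\Delta=\sum_{k\in\Z}\big(r(\sigma^k(xy))-r(\sigma^k(x'y))-r(\sigma^k(xy'))+r(\sigma^k(x'y'))\big).
\]
The $k$-th term is $O(\theta^{|k|})$. We regard $\Delta$ as a random variable, by drawing $x,x',y,y'$ independently from the laws $\mm^-$ and $\mm^+$ of the past and of the future. Our non-lattice condition reads:
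\begin{equation}\label{NL}
\text{for every }\eps>0,\qquad \E(1-\cos(b\Delta))\ge|b|^{-\eps}\quad\text{for all large }|b|.
\end{equation}
By the Riemann--Lebesgue lemma, it holds whenever the law of $\Delta$ is not purely singular.

\begin{Theorem}\label{flow}
Assume {\rm(F1)--(F3)} and \eqref{NL}. Assume also that $\int e^{cr^\gamma}d\mm<\infty$ for some $c>0$ and $\gamma\in(0,1]$. If $\gamma=1$, then $(\phi_1,\nu)$ has Gaussian concentration. If $\gamma<1$, it has concentration of order $\gamma$.
\end{Theorem}

Consider the billiard flow on the two-dimensional torus outside finitely many disjoint convex $C^3$ obstacles with nonvanishing curvature, and assume that the horizon is finite. Incoming and outgoing vectors are identified at collisions, the phase space carries the quotient distance, and $\nu$ is the Liouville measure.

\begin{Corollary}\label{Lorentz}
The time-one map of this flow has Gaussian concentration.
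\end{Corollary}

\section{An example of a flow with slow decay of correlations}\label{Sec:ex}

Let the letters $\omega_i=(\xi_i,\ell_i,H_i)$ be independent and identically distributed, with independent components. Here $\xi_i$ is uniform on $\{0,1\}$, $\PP(\ell_i=k)$ is proportional to $e^{-\sqrt k}$ for $k\ge1$, and $H_i$ is a positive integer. Set
\[
r(\omega)=H_0+\xi_{-1}2^{-\ell_0}.
\]
Let $X$ be the space of $1$-Lipschitz functions $z\colon\R\to[0,1]$, with $d(z,z')=\sup_te^{-|t|}|z(t)-z'(t)|$, and let $\phi_t$ be the translation flow. The successive values $r(\sigma^k\omega)$, $k\in\Z$, are the gaps of a discrete set containing $0$. Let $\pi\omega$ be the distance to this set, truncated at $1$, and define $\nu$ as in (F3).

\begin{Proposition}\label{example}
In both cases below, {\rm(F1)--(F3)} and \eqref{NL} hold.
\begin{enumerate}
\item[a)] Let $\PP(H_0>n)=e^{-n^\gamma}$ with $\gamma<1$. Then \eqref{Cg} holds, and there are $c>0$ and a Lipschitz function $\varphi$ with $\nu(\varphi)=0$ such that
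$\nu(|\sum_{i<n}\varphi\circ\phi_i|\ge cn)\ge ce^{-n^\gamma}$ for all $n\geq1$.
\item[b)] Let $H_0=1$. Then \eqref{G} holds. However, for every large $n$ there is $\varphi$ with $\|\varphi\|_{\rm Lip}\le1$ and ${\rm cov}_\nu(\varphi,\varphi\circ\phi_n)\ge e^{-C(\log n)^2}$.
\end{enumerate}
\end{Proposition}

So the order of concentration is dictated by the return times. A slow rate of mixing caused by the flow direction need not affect it.

\section{Proofs}\label{Sec:proofs}

The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on $\eta$, but not on $K$, $n$ or $p$.

\subsection{Proof of Theorem \ref{crit}}

We may assume that ${\rm diam}\,X\le1$ and $L\ne0$. As in \cite{CDM}, stretched exponential increments are handled by an inequality of Fan, Grama and Liu.

\begin{Lemma}\label{mart}
Let $(\xi_k)$ be a finite sequence of martingale differences for a filtration $({\mathcal H}_k)$, with $|\xi_k|\le w_k\zeta_k$. Assume that $\E(\exp(c\zeta_k^\gamma)|{\mathcal H}_{k-1})\le C$, that $w_k$ is ${\mathcal H}_{k-1}$-measurable, and that $w_k\le w$ and $\sum w_k^2\le V^2$ for some constants $w\le V$. Then $\|\sum\xi_k\|_p\le C'(\sqrt p\,V+p^{1/\gamma}w)$.
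\end{Lemma}

\begin{proof}
Let $\xi_k'=\xi_k/(C_0w)$ with $C_0$ large, so that $\sum_k\E(\xi_k'^2e^{|\xi_k'|^\gamma}|{\mathcal H}_{k-1})\le u:=V^2/w^2$. Since $u\ge1$, this implies
\[
\PP\Big(\Big|\sum\xi_k'\Big|\ge x\Big)\le4\exp\Big(-\frac{x^2}{C(u+x^{2-\gamma})}\Big),
\]
by \cite[Theorem 2.1]{FGL} if $\gamma<1$, and by Bernstein's inequality for martingales if $\gamma=1$. It remains to integrate in $x$.
\end{proof}

\noindent{\bf Step 1: choice of an origin.}
Let $K^0$ be the function to be studied, with $n_0$ variables. Let $n$ be a large power of $2$, let $v\in[n/4,n/2)$ be an integer, and put $K(x_0,\dots,x_{n-1})=K^0(x_v,\dots,x_{v+n_0-1})$. From now on $(L_i)$ are the constants of $K$, extended by $0$ to $\Z$. Their norms are those of the constants of $K^0$. The letter $N$ ranges over $1,2,4,\dots,n/2$. Set
\[
L[s,t)=\sum_{s\le i<t}L_i,\qquad L^*(m)=\sup_{h\ge1}\frac{L[m-h,m+h)}h,\qquad V_N^2=N\sum_{m\in N\Z}L^*(m)^2 .
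\]
We have $\|L^*\|_\infty\le2\|L\|_\infty$, and $\|L^*\|_2\le C\|L\|_2$ by the Hardy--Littlewood inequality. The mean of $V_N^2$ over $v$ is at most $2\|L^*\|_2^2$. As $0<\beta<1/2$, we can fix $v$ such that
\begin{equation}\label{shift}
\sum_N(N^{-\beta}+N^{\beta-1/2})V_N\le C\|L\|_2 .
\end{equation}

\noindent{\bf Step 2: renewal estimates.}
Let $J(s)=\min\{j:t_j\ge s\}$. This is a bounded stopping time, and we write $\E_s=\E(\cdot|\cG_{J(s)})$. Put
\[
z_l=L[t_{l-1},t_{l-1}+2h_l),\qquad A_j=\sum_{l=1}^j\theta^{j-l}z_l .
\]
By (A2),
\begin{equation}\label{approx}
\sum_{i<t_j}L_i\,d(Z_i,Z_i^j)\le CA_j .
\end{equation}
On $\{t_j<m\}$ write $A_{J(m)}=\theta^{J(m)-j}A_j+A_{j,m}$. We claim that on this event, for every $k\ge1$,
\begin{equation}\label{renewal}
\E(\theta^{J(m)-j}|\cG_j)\le C_k(m-t_j)^{-k},\qquad \E(A_{j,m}^2|\cG_j)\le CL^*(m)^2 .
\end{equation}
Indeed, if $J(m)-j=u$, one of $h_{j+1},\dots,h_{j+u}$ is at least $(m-t_j)/u$. By (A1) this has conditional probability at most $C_ku^{k+1}(m-t_j)^{-k}$, which gives the first bound. Next, if $t_{l-1}=s<m$, then $z_l\le2h_l(m-s)L^*(m)$. Hence
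\[
A_{j,m}\le2L^*(m)\sum_{s<m}(m-s)Y_s,\qquad Y_s=\sum_{l>j}{\bf 1}_{t_{l-1}=s}\,h_l\,\theta^{J(m)-l}.
\]
At most one term of $Y_s$ is nonzero. Condition the $l$-th term on $\cG_{l-1}$, and use the Cauchy--Schwarz inequality and the first bound with $k=12$. This gives $\E(Y_s^2|\cG_j)\le C(m-s)^{-6}$. The second bound follows by Minkowski's inequality.

\medskip
\noindent{\bf Step 3: the dyadic decomposition.}
For $0<m<n$, let $N(m)$ be the largest power of $2$ dividing $m$, and let $m^\pm=m\pm N(m)$. Define probability measures $Q_m$ on $X^{[m,n)}$ by $Q_m=\mu_{N(m)}\otimes Q_{m^+}$, with $Q_n$ trivial. For $1\le s\le n$ and $0<m<n$, set
\[
U_s=\int K(Z_0^{J(s)},\dots,Z_{s-1}^{J(s)},y)\,Q_s(dy),\qquad R_m=\E_mU_{m^+}-U_m .
\]
Then
\[
U_{m^+}-\E_{m^-}U_{m^+}=(U_{m^+}-\E_mU_{m^+})+(U_m-\E_{m^-}U_m)+(R_m-\E_{m^-}R_m).
\]
This identity splits the dyadic interval $[m^-,m^+)$ into its two halves. Starting from $[0,n)$ and iterating, we get
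\begin{equation}\label{dec}
U_n-\E_0U_n=\sum_{s=0}^{n-1}(U_{s+1}-\E_sU_{s+1})+\sum_{m=1}^{n-1}(R_m-\E_{m^-}R_m).
\end{equation}

\noindent{\bf Step 4: the size of $R_m$.}
Let $j=J(m)$, $N=N(m)$ and $g=\lceil N^\beta\rceil$. Consider the $\cG_{J(m)}$-measurable function
\[
K_m(x_m,\dots,x_{m^+-1})=\int K(Z_0^j,\dots,Z_{m-1}^j,x_m,\dots,x_{m^+-1},y)\,Q_{m^+}(dy),
\]
and write $K_m(Z)=K_m(Z_m,\dots,Z_{m^+-1})$. We have $U_m=\mu_N(K_m)$. If $m^+\le t_j$, then $J(m^+)=j$ and $U_{m^+}$ is a value of $K_m$. So
\begin{equation}\label{inside}
|R_m|\le L[m,m^+)\qquad\text{on }\{m^+\le t_{J(m)}\}.
\end{equation}
In general, \eqref{approx} and \eqref{renewal} give
\[
\E_m|U_{m^+}-K_m(Z)|\le C\,\E_m(A_j+A_{J(m^+)})\le C(A_j+L^*(m^+)).
\]
Now fix the variables of $K_m$ with index less than $t_j+g$ at some point of $X$, and apply (A3) to the others. Since $\mu$ is shift invariant,
\[
|\E_mK_m(Z)-\mu_N(K_m)|\le2L[m,t_j+g)+CN^{\beta-1}L[m,m^+).
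\]
Comparing $t_j-m$ with $g$, we see that
\[
L[m,t_j+g)\le L[m,m+2g)+L[m,2t_j-m)\le2gL^*(m)+z_j .
\]
Altogether, for some constant $C_1$,
\begin{equation}\label{Rm}
|R_m|\le C_1(A_{J(m)}+b_m),\qquad b_m=N(m)^\beta(L^*(m)+L^*(m^+)).
\end{equation}
Let $R_m'$ be the point of $[-2C_1b_m,2C_1b_m]$ closest to $R_m$, and let $R_m''=R_m-R_m'$. Then $|R_m''|\le|R_m|$ and $|R_m''|\le C_1(A_{J(m)}-b_m)^+$. From $(x-b)^+\le x^2/b$ and \eqref{renewal} we obtain, for any $j$, on $\{t_j<m\}$,
\begin{equation}\label{excess}
\E\big(|R_m''|\,\big|\cG_j\big)\le C\big(A_j(m-t_j)^{-2}+N(m)^{-\beta}L^*(m)\big).
\end{equation}

\noindent{\bf Step 5: the truncated terms.}
For fixed $N$, the intervals $[m^-,m^+)$ with $N(m)=N$ are disjoint. The corresponding variables $R_m'-\E_{m^-}R_m'$ are therefore martingale differences, bounded by $4C_1b_m$. By Azuma's inequality and \eqref{shift},
\begin{equation}\label{part1}
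\Big\|\sum_m(R_m'-\E_{m^-}R_m')\Big\|_p\le C\sqrt p\sum_NN^{\beta-1/2}V_N\le C\sqrt p\,\|L\|_2 .
\end{equation}

\noindent{\bf Step 6: the remaining terms.}
We gather them into one martingale, so that a long excursion is not counted once at every scale. For $s\le s'$ and any bounded variable $Y$,
\[
\E_{s'}Y-\E_sY=\sum_{j\geq1}{\bf 1}_{s\le t_{j-1}<s'}\big(\E(Y|\cG_j)-\E(Y|\cG_{j-1})\big).
\]
So what is left of \eqref{dec} equals $\sum_{j=1}^nD_j$, where $D_j=0$ if $t_{j-1}\ge n$, and where, on $\{t_{j-1}=s\}$ with $s<n$,
\[
D_j=\E(\Gamma_s|\cG_j)-\E(\Gamma_s|\cG_{j-1}),\qquad \Gamma_s=U_{s+1}+\sum_{m\in\cM(s)}R_m'' .
\]
Here $\cM(s)=\{0<m<n:m^-\le s<m\}$. This set has at most one element of each scale $N$, and the intervals $[m,m^+)$, $m\in\cM(s)$, are disjoint. Put
\[
w(s)=L^*(s)+\sum_{m\in\cM(s)}N(m)^{-\beta}L^*(m).
\]
Clearly $\|w\|_\infty\le C\|L\|_\infty$. Each $m$ lies in $\cM(s)$ for $N(m)$ values of $s$, so by \eqref{shift}
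\[
\|w\|_2\le\|L^*\|_2+\sum_NN^{-\beta}V_N\le C\|L\|_2 .
\]
On $\{t_{j-1}=s\}$ the terms of $\Gamma_s$ are controlled as follows.
\begin{itemize}
\item By \eqref{approx}, $U_{s+1}$ is within $CA_j$ of a $\cG_{j-1}$-measurable variable. To see this, replace $Z_i^j$ by $Z_i^{j-1}$ for $i<s$, and $Z_s^j$ by a fixed point.
\item By \eqref{inside}, the terms with $m^+\le t_j$ add up to at most $z_j$.
\item At most one term has $m\le t_j<m^+$, and it is bounded by $C_1A_j$.
\item By \eqref{excess}, the terms with $m>t_j$ contribute at most $C(A_j+w(s))$ to $\E(\Gamma_s|\cG_j)$.
\end{itemize}
Hence $|D_j|\le C(A_j+\E(A_j|\cG_{j-1})+w(t_{j-1}))$. Since $z_l\le2h_lw(t_{l-1})$ and $h_l\ge1$, it follows that
\[
|D_j|\le C\sum_{k=0}^{j-1}\theta^k\,h_{j-k}\,w(t_{j-k-1}).
\]
Split $D_j$ proportionally to the terms of this sum, and center each piece conditionally on $\cG_{j-1}$. This gives $D_j=\sum_{k<j}D_{j,k}$, where $D_{j,k}$ is $\cG_j$-measurable and
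\[
\E(D_{j,k}|\cG_{j-1})=0,\qquad|D_{j,k}|\le C\theta^k\,h_{j-k}\,w(t_{j-k-1}).
\]
Fix $k$, and let $j$ run over one residue class modulo $k+1$. Along this class the $\sigma$-algebra preceding $\cG_j$ is $\cG_{j-k-1}$. Since the times $t_l$ are distinct, Lemma \ref{mart} applies with the bounds $C\theta^k\|L\|_\infty$ and $C\theta^k\|L\|_2$. Summing over the classes and over $k$, we get
\begin{equation}\label{part2}
\Big\|\sum_jD_j\Big\|_p\le C\big(\sqrt p\,\|L\|_2+p^{1/\gamma}\|L\|_\infty\big).
\end{equation}

\noindent{\bf Step 7: conclusion.}
Let $n\to\infty$, and write $K(Z)=K(Z_0,\dots,Z_{n-1})$. By \eqref{approx} and \eqref{renewal}, $\E|U_n-K(Z)|\le CL^*(n)\to0$. Apply (A3), with $j=0$ and $N=n$, to Lipschitz functions of $K$; this is possible because $\lceil n^\beta\rceil\le v$. It shows that $K(Z)$ converges in law to $K^0$ under $\mu_{n_0}$, and that $\E_0K(Z)\to\mu_{n_0}(K^0)$. All these variables are uniformly bounded, so \eqref{dec}, \eqref{part1} and \eqref{part2} imply \eqref{mom}.

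If $\gamma=1$ we use a truncation from \cite{CG12}. Fix the variables with $L_i>\|L\|_2/\sqrt p$ at some point of $X$. This changes the function by at most $\sqrt p\,\|L\|_2$. For the new function, the second term of \eqref{mom} is at most $\sqrt p\,\|L\|_2$. \hfill$\square$

\subsection{Proof of Theorem \ref{PH}}

Obviously b) implies c). Property a) is the same for $T$ and for an iterate $T^q$, and c) passes from $T$ to $T^q$. Property b) passes from $T^q$ to $T$, by grouping the variables in blocks of length $q$. So we may assume that $T^{-1}$ contracts the distance $d_u$ along unstable leaves by a factor $1/20$.

We write $B^u(y,r)$ for the balls of $d_u$, and $m^u$ for the leaf volume. We use the following classical facts (see \cite{PS,PSW} and \cite[Chapter 11]{BDV}), valid for some small $\alpha,\eps_0>0$.
\begin{itemize}
\item $E^u$ and $J^u$ are $\alpha$-H\"older, and $d\le d_u\le2d$ on each $B^u(y,\eps_0)$.
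\item Each point of $B^u(y,\eps_0/4)$ is within $Cd(y,y')^\alpha$ of $B^u(y',\eps_0/2)$.
\item In foliation boxes, the conditional densities $\rho$ of $\nu$ satisfy $|\log\rho(x)-\log\rho(y)|\le Cd_u(x,y)^\alpha$.
\end{itemize}
Put $J_N^u=\prod_{j<N}J^u\circ T^j$. The first lemma replaces center-stable holonomy over a finite time.

\begin{Lemma}\label{hol}
Let $N\ge1$ and $\delta=d(y,y')^\alpha$. If $N^{2a+1}\delta^\alpha$ is small enough, there is an injective $C^1$ map $H\colon B^u(y,\eps_0/4)\to B^u(y',\eps_0)$ such that
\[
d(T^jx,T^jHx)\le CN^a\delta\quad(0\le j\le N),\qquad|{\rm Jac}\,H-1|\le CN^{a+1}\delta^\alpha .
\]
\end{Lemma}

\begin{proof}
Let $x_j=T^jx$. By transversality, define inductively $x_j'=\exp_{x_j}w_j$, with $w_j\in E^{cs}(x_j)$ small, by the conditions $x_0'\in B^u(y',\eps_0)$ and $x_{j+1}'\in B^u(Tx_j',\eps_0)$. Then $|w_0|\le C\delta$. The point $Tx_j'$ is within $C|w_j|^2$ of $\exp_{x_{j+1}}(DTw_j)$. Therefore
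\[
d_u(Tx_j',x_{j+1}')+|w_{j+1}-DTw_j|\le C|w_j|^2 .
\]
By (P1), $|w_j|\le CN^a(\delta+\sum_{i<j}|w_i|^2)$ for $j\le N$. Since $N^{2a+1}\delta$ is small, induction gives $|w_j|\le CN^a\delta$, and the construction can be continued up to time $N$.

Fix a smooth bundle $\tilde E$ complementary to $E^u$. Let $z$ be the point of $B^u(x_N',\eps_0)$ of the form $\exp_{x_N}v$ with $v\in\tilde E(x_N)$ small, and set $Hx=T^{-N}z$. We have $|v|+d_u(z,x_N')\le C|w_N|$. Backward contraction gives $d_u(T^jHx,x_j')\le CN^a\delta$, and the first estimate follows.

The map $H$ is continuous. By the implicit function theorem, $\tilde H=T^NHT^{-N}\colon x_N\mapsto z$ is then $C^1$. In a chart, its derivative sends $e\in E^u(x_N)$ to
\[
e+\xi+O\big(|v|(|e|+|\xi|)\big),\qquad\text{for some }\xi\in\tilde E(x_N).
\]
This vector lies in $E^u(z)$, which makes an angle $O(|v|^\alpha)$ with $E^u(x_N)$. So $|\xi|\le C|v|^\alpha|e|$, and ${\rm Jac}\,\tilde H=1+O(|v|^\alpha)$. Also $|\log J_N^u(x)-\log J_N^u(Hx)|\le CN(N^a\delta)^\alpha$. This proves the second estimate.

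Finally, suppose that $Hx=H\bar x$. The orbits of $x$ and $\bar x$ stay $CN^a\delta$-close for $d$ up to time $N$, hence also for $d_u$, by induction on time. Small discs $\exp_p\tilde E(p)$ centered at nearby points $p$ of a leaf are disjoint. So $T^Nx=T^N\bar x$.
\end{proof}

For small $\eps$, define
\[
S_\eps G(y)=c_0\,\eps^{-\dim E^u}\int_{B^u(y,\eps_0)}\Big(1-\frac{d(x,y)}\eps\Big)^+G(x)\,m^u(dx),
\]
with $c_0$ such that $S_\eps1=1+O(\eps^\alpha)$. The operator $S_\eps$ is symmetric with respect to $m^u$. A partition of unity and the regularity of the conditional densities give
\begin{equation}\label{sym}
|\nu(F\,S_\eps G)-\nu(G\,S_\eps F)|\le C\eps^\alpha\,\nu(|F|)\,\|G\|_\infty .
\end{equation}
Let $\cK_N^\eta$ be the set of functions $K_T$, where $K$ is separately H\"older of order $\eta$ on $X^N$, with $|K|\le1$ and $\sum L_i\le1$. For $G\in\cK_N^\eta$ we claim that
\begin{equation}\label{holder}
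|S_\eps G(y)-S_\eps G(y')|\le C\eps^{-1}N^{2a+1}d(y,y')^{\alpha^2\eta}.
\end{equation}
We may assume that $\eps^{-1}N^{2a+1}d(y,y')^{\alpha^2\eta}$ is small, so that Lemma \ref{hol} applies. Restrict the integral defining $S_\eps(1+G)(y')$ to $H(B^u(y,2\eps))$ and change variables. The kernel changes by $O(N^a\delta/\eps)$, the function by $O((N^a\delta)^\eta)$, and the Jacobian is $1+O(N^{a+1}\delta^\alpha)$. So $S_\eps(1+G)(y)-S_\eps(1+G)(y')$ is at most the right-hand side of \eqref{holder}. Exchanging $y$ and $y'$, and subtracting the case $G=0$, proves the claim.

The next lemma is a form of Margulis' thickening argument. It does not use mixing.

\begin{Lemma}\label{thick}
Fix $\eta$ and $q\ge1$, and let $\eps=n^{-q}$. There is $C>0$ with the following property. For all large $n$ and all $y\in X$, there is a probability density $F$ for $\nu$, with $\|F\|_{C^{\alpha^2}}\le n^C$, such that for all $G\in\cK_{n^3}^\eta$ and $n\le g\le2n$,
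\[
\big|S_\eps(G\circ T^g)(y)-\nu\big(F\cdot(S_\eps G)\circ T^g\big)\big|\le C\eps^\alpha .
\]
\end{Lemma}

\begin{proof}
By \eqref{holder}, there is $q'$ such that all the functions $S_\eps(G\circ T^g)$ vary by at most $\eps$ on $B(y,n^{-q'})$. Let $f$ be the probability density proportional to $(1-n^{q'}d(y,\cdot))^+$, and let $F=S_\eps f$. By (P2), $\|f\|_{\rm Lip}\le n^C$. By \eqref{holder} with $N=1$, $\|F\|_{C^{\alpha^2}}\le n^C$. In particular $F\circ T^{-g}$ varies by at most $n^C20^{-\alpha^2n}$ on unstable balls of radius $2\eps$. Write $\approx$ for equality up to $O(\eps^\alpha)$. Using \eqref{sym} twice,
\begin{multline*}
S_\eps(G\circ T^g)(y)\approx\nu(f\,S_\eps(G\circ T^g))\approx\nu(F\cdot G\circ T^g)=\nu(G\cdot F\circ T^{-g})\\
\approx\nu(G\,S_\eps(F\circ T^{-g}))\approx\nu(F\cdot(S_\eps G)\circ T^g).
\end{multline*}
Since $\nu(F)\approx1$, we may normalize $F$.
\end{proof}

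\noindent{\bf Proof that a) implies b).}
We check (A1)--(A3) for the distance $d^\eta$, with $t_j=j$ and $\beta=1/3$. The filtration is built like the dyadic cubes of Christ \cite{Chr}.

Fix an unstable leaf $W$. For $j\ge0$, choose and enumerate a maximal $1$-separated subset ${\mathcal N}_j$ of $(T^jW,d_u)$. To each $y\in{\mathcal N}_{j+1}$ assign as parent a point of ${\mathcal N}_j$ closest to $T^{-1}y$. Given $x\in W$, consider the sequences $(y_j)$ such that $y_j$ is the parent of $y_{j+1}$ and $d_u(T^jx,y_j)\le20/19$ for all $j$. This inequality passes from a point to its parent, so such sequences exist by K\"onig's lemma. Let $(y_j(x))$ be the first one in lexicographic order. The cells $C_j(y)=\{x:y_j(x)=y\}$ form nested Borel partitions of $W$, and
\begin{equation}\label{cubes}
B^u(y,1/4)\subset T^jC_j(y)\subset B^u(y,2).
\end{equation}
For the first inclusion, note that $d_u(T^jx,y)<1/4$ implies $d_u(T^{-1}y_{j+1}(x),y)<1/2$.

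Let $\PP$ be the normalized leaf volume on one cell of generation $0$. Let $\cG_j$ be generated by $y_j$, and put $Z_i=T^ix$ and $Z_i^j=T^{i-j}y_j$. Then (A1) and (A2) are clear. Given $\cG_j$, the point $Z_j$ has a density $\rho$ with respect to $m^u$, supported on $D=T^jC_j(y_j)$ and proportional there to $1/J_j^u\circ T^{-j}$. By \eqref{cubes} and backward contraction, $\rho$ is uniformly $\alpha$-H\"older and bounded above and below on $D$.

We next show that $D$ has a thin boundary. For $k\ge j$, consider the event that $x$ and $T^{-k}y_k$ lie in the same cell of generation $k+1$. By \eqref{cubes}, it has conditional probability at least $c$ given $\cG_k$. On this event $d_u(T^kx,y_k)\le1/5$, so that $B^u(Z_j,\|DT\|_\infty^{j-k}/20)\subset D$. Hence, for some $\alpha'\in(0,\alpha]$,
\[
\PP\big(B^u(Z_j,2\eps)\not\subset D\,\big|\,\cG_j\big)\le C\eps^{\alpha'}.
\]
At points $z$ with $B^u(z,2\eps)\subset D$ we have $S_\eps\rho=\rho+O(\eps^\alpha)$. Since $S_\eps\rho$ has mass $1+O(\eps^\alpha)$, it follows that $\int|S_\eps\rho-\rho|\,dm^u\le C\eps^{\alpha'}$.

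Let $G\in\cK_N^\eta$, $n=g=\lceil N^{1/3}\rceil$ and $\eps=n^{-2/\alpha'}$. We may assume that $N$ is large. By the symmetry of $S_\eps$,
\[
\E(G(Z_{j+g})|\cG_j)=\int\rho\,S_\eps(G\circ T^g)\,dm^u+O(n^{-2}).
\]
In Lemma \ref{thick}, both $F$ and $S_\eps G$ have H\"older norms bounded by a power of $n$. So a), Remark \ref{moll} and \eqref{sym} give, uniformly on $X$,
\[
S_\eps(G\circ T^g)=\nu(S_\eps G)+O(n^{-2})=\nu(G)+O(n^{-2}).
\]
This is (A3), and b) follows from Theorem \ref{crit}.

\medskip
\noindent{\bf Proof that c) implies a).}
Let $\|\psi\|_{\rm Lip}\le1$ and $\nu(\psi)=0$. Fix $q\ge1$, let $n$ be large and $\eps=n^{-q}$, and set
\[
M_k=\eps^\alpha+\max_{k\le l\le n^2}\|S_\eps(\psi\circ T^l)\|_\infty .
\]
Let $k+2n\le l\le n^2$ and $y\in X$. For $n\le g<2n$ put $\psi_g=S_\eps(\psi\circ T^{l-g})$, and let $K=n^{-1}\sum_g\psi_g(x_g)$. By \eqref{sym}, $\nu(K_T)=O(\eps^\alpha)$. Averaging Lemma \ref{thick} over $g$, we get
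\[
S_\eps(\psi\circ T^l)(y)=\nu\big(F\,(K_T-\nu(K_T))\big)+O(\eps^\alpha).
\]
By \eqref{holder}, $|\psi_g(x)-\psi_g(x')|\le\min(2M_k,n^Cd(x,x')^{\alpha^2})$. Since $M_k\ge n^{-q}$, this is at most $2M_kn^{1/8}d(x,x')^\eta$ for some small $\eta$ depending on $q$. For this $\eta$, the function $K$ has $\|L\|_2\le2M_kn^{-3/8}$. By c) and H\"older's inequality with $p=\log n$,
\[
\big|\nu\big(F\,(K_T-\nu(K_T))\big)\big|\le C\|F\|_\infty^{1/p}\sqrt p\,\|L\|_2\le CM_kn^{-3/8}\sqrt{\log n}.
\]
Hence $M_{k+2n}\le M_k/2+C\eps^\alpha$ for large $n$. Iterating $\lfloor n/4\rfloor$ times, we get $\|S_\eps(\psi\circ T^l)\|_\infty\le C\eps^\alpha$ for $n^2/2\le l\le n^2$. If $\|\varphi\|_{\rm Lip}\le1$, then $S_\eps\varphi=\varphi+O(\eps^\alpha)$. So \eqref{sym} gives $|\nu(\varphi\cdot\psi\circ T^l)|\le Cn^{-q\alpha}$ for these $l$. Since $q$ is arbitrary, a) follows. \hfill$\square$

\subsection{Proof of Corollary \ref{entropy}}

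A joining for an iterate of $T$ can be averaged into a joining for $T$, so we keep the normalization above. Fix a small $\eps$, and let $B_n(x,\eps)$ be the ball for the distance $\max_{0\le j\le n}d(T^jx,T^jx')$.

Take $q$ large and $y'\in B(x,n^{-q})$, and apply Lemma \ref{hol} with $y=x$ and $N=n$. For large $n$, the set $T^{-n}B^u(T^nHx,\eps/2)$ is contained in $B_n(x,\eps)\cap B^u(y',\eps/2)$. Its leaf volume is at least $c_\eps/J_n^u(x)$. So $S_\eps{\bf 1}_{B_n(x,\eps)}\ge c_\eps/J_n^u(x)$ on $B(x,n^{-q})$. By \eqref{sym} and (P2), for large $n$,
\[
\nu(B_n(x,\eps))\ge n^{-C}/J_n^u(x).
\]
Draw $x$ from $\nu'$, and then $y$ from $\nu$ conditioned on $B_n(x,\eps)$. The law of $y$ has density
\[
f(y)=\int_{B_n(y,\eps)}\frac{\nu'(dx')}{\nu(B_n(x',\eps))}\le n^Ce^{Cn\eps^\alpha}J_n^u(x)\,\nu'(B_n(x,2\eps))
\]
with respect to $\nu$. Let $I_n=\nu(f\log f)=\E\log f(y)$. By Fatou's lemma and the Brin--Katok formula \cite{BK},
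\[
\limsup_{\eps\to0}\limsup_{n\to\infty}\frac{I_n}n\le\int\log J^u\,d\nu'-h(\nu').
\]
By the Bobkov--G\"otze duality \cite{BG}, \eqref{G} with $L_i=1$ provides a coupling of $y$ with a point $z$ of law $\nu$ such that $\E\sum_{i<n}d(T^iy,T^iz)^\eta\le C\sqrt{nI_n}$. Average the laws of $(T^ix,T^iz)$ over $i<n$. Any weak limit as $n\to\infty$ is a joining of $\nu'$ and $\nu$, with cost at most $\eps^\eta+C\limsup_n\sqrt{I_n/n}$. Let $\eps\to0$. \hfill$\square$

\subsection{Proof of Theorem \ref{flow}}

\noindent{\bf Reductions.}
Put $\Pi(\omega,u)=\phi_u\pi\omega$ for $u\ge0$, and extend $\Pi$ to $u\in\R$ by the rule $\Pi(\omega,u+r(\omega))=\Pi(\sigma\omega,u)$. We first apply Sinai's coboundary argument. Fix a letter $a_*$, let $\hat\omega$ be $\omega$ with its future replaced by $a_*a_*\cdots$, and put
\[
v(\omega)=\sum_{k\ge1}\big(r(\sigma^{-k}\omega)-r(\sigma^{-k}\hat\omega)\big).
\]
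The function $v$ is bounded and H\"older, and $r+v-v\circ\sigma$ depends only on $(\omega_i)_{i\le0}$. Replace $r$ by this function and $\Pi(\omega,u)$ by $\Pi(\omega,u-v(\omega))$. Then group the letters into words of a large fixed length. These operations do not change $\nu$ or $\Delta$. They preserve the moment condition and (F1)--(F3), with other constants.

So we may assume that $r\ge1$ and that $r(\omega)=r(xa)$ depends only on $x=\omega^-$ and $a=\omega_0$. By (F1) and (F2),
\begin{equation}\label{tails}
\sup_x\sum_ap(a|x)e^{c\,r(xa)^\gamma}<\infty .
\end{equation}
Put $r_j=\sum_{i<j}r\circ\sigma^i$. If $\omega$ and $\omega'$ agree on $[-k,j+k)$, then $|r_i(\omega)-r_i(\omega')|\le C\theta^k$ for $i\le j$. Hence
\begin{equation}\label{Pi}
d(\Pi(\omega,u),\Pi(\omega',u))\le C\theta^k\qquad(0\le u\le r_j(\omega)).
\end{equation}
By (F1), if two pasts share their last $k$ letters, the corresponding conditional laws of the future have density ratio $\exp(O(\theta^k))$. In particular $\mm\ge c\,\mm^-\otimes\mm^+$.

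\medskip
\noindent{\bf Twisted operators.}
Fix $\eta$, and put $\vartheta=\theta^{\eta/2}$ and $\langle b\rangle=1+|b|$. For a function $f$ of the past, let $|f|_\vartheta$ be the best constant such that $|f(x)-f(x')|\le|f|_\vartheta\,\vartheta^k$ whenever $x$ and $x'$ share their last $k\ge0$ letters. Let $\cB$ be the Banach space with norm $\|f\|_\infty+|f|_\vartheta$. Define
\[
P_bf(x)=\sum_ap(a|x)e^{ibr(xa)}f(xa),\qquad b\in\R .
\]
The usual distortion estimates give
\begin{equation}\label{LY}
|P_b^nf|_\vartheta\le C_2\langle b\rangle\|f\|_\infty+\vartheta^n|f|_\vartheta ,
\end{equation}
and $P_0^n$ converges exponentially fast on $\cB$ to $f\mapsto\mm^-(f)$. By \eqref{tails}, $b\mapsto P_b$ is $C^\infty$. The next proof uses the norms of Dolgopyat \cite{Do98} and a four-point argument in the spirit of \cite{Do98,Che}.

\begin{Lemma}\label{res}
The function ${\mathcal R}(b)=ib(I-P_b)^{-1}$ is defined for $b\ne0$ and extends to a $C^\infty$ function on $\R$. For all $k\geq0$, $\|{\mathcal R}^{(k)}(b)\|_{\cB\to\cB}\le C_k\langle b\rangle^3$.
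\end{Lemma}

\begin{proof}
Let $b\ne0$ and $\delta_b=\E(1-\cos(b\Delta))$. If $\delta_b$ vanished, so would $\delta_{kb}$ for all integers $k$, contrary to \eqref{NL}. So $\delta_b>0$. Put $\|f\|_{(b)}=\max(\|f\|_\infty,|f|_\vartheta/(4C_2\langle b\rangle))$. By \eqref{LY}, $\|P_b^j\|_{(b)}\le2$ for all $j$. Let $n=\lceil C_3\log(4\langle b\rangle/\delta_b)\rceil$ with $C_3$ large. We claim that
\begin{equation}\label{contr}
\|P_b^{3n}\|_{(b)}\le1-c\delta_b .
\end{equation}
Let $\|f\|_{(b)}\le1$, $\tilde f=P_b^{2n}f$ and $e=1-\mm^-(|\tilde f|^2)$. The function
\[
F(\omega)=\overline{\tilde f((\sigma^{-n}\omega)^-)}\,\exp\big(ib\,r_{2n}(\sigma^{-n}\omega)\big)\,f((\sigma^n\omega)^-)
\]
satisfies $|F|\le1$ and $\mm(F)=1-e$. So $\mm(|1-F|^2)\le2e$. Since $\mm\ge c\,\mm^-\otimes\mm^+$, the product
\[
\Xi=F(xy)\,\overline{F(x'y)}\,\overline{F(xy')}\,F(x'y')
\]
satisfies $\E|1-\Xi|^2\le Ce$. In this product the factors $\tilde f$ pair into squared moduli. So do the factors $f$, up to $O(\langle b\rangle\vartheta^n)$. Hence $\Xi=\varrho\exp(ib\Delta)+O(\langle b\rangle\vartheta^n)$ with $0\le\varrho\le1$. Using $|1-z|\le2|1-\varrho z|$ for $|z|=1$, we get
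\[
2\delta_b=\E|1-\exp(ib\Delta)|^2\le Ce+C\langle b\rangle^2\vartheta^{2n}.
\]
Thus $e\ge c\delta_b$. Since $|\tilde f|^2$ has norm at most $C\langle b\rangle$ in $\cB$, the choice of $n$ gives
\[
|P_b^{3n}f|^2\le P_0^n(|\tilde f|^2)\le1-c\delta_b/2 .
\]
Together with \eqref{LY}, this proves \eqref{contr}.

It follows that $I-P_b$ is invertible, with $\|(I-P_b)^{-1}\|_{(b)}\le Cn/\delta_b$. By \eqref{NL}, this is $O(|b|^\eps)$ at infinity, for every $\eps>0$. By \eqref{tails}, each derivative of $P_b$ has norm $\|\cdot\|_{(b)}$ bounded uniformly in $b$. So each derivative of $(I-P_b)^{-1}$ is $O(|b|)$ in this norm. Returning to the norm of $\cB$ costs a factor $C\langle b\rangle$, which gives the stated bound at infinity. Near $0$, the operator $P_b$ has a smooth simple eigenvalue $1+ib\,\mm(r)+O(b^2)$, and the rest of its spectrum stays away from $1$. So ${\mathcal R}$ is smooth at $0$.
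\end{proof}

\noindent{\bf Loss of memory.}
Let $K$ be separately H\"older of order $\eta$ on $X^N$, with $|K|\le1$ and $\sum L_i\le1$. Its expected value, given a return at time $t\in\R$ with past $x$, is
\[
\Phi(x,t)=\E\big(K\big((\Pi(\omega,i-t))_{0\le i<N}\big)\,\big|\,\omega^-=x\big).
\]
We show that, uniformly in $N$, $K$ and $x$,
\begin{equation}\label{memory}
|\Phi(x,t)-\nu(K_T)|\le Ct^{-2}\qquad(t\le-1).
\end{equation}
The function $\Phi$ is bounded, uniformly $\eta$-H\"older in $t$, and satisfies
\begin{equation}\label{harm}
\Phi(x,t)=\sum_ap(a|x)\Phi(xa,t+r(xa)).
\end{equation}
If $t\le0$ and $x,x'$ share their last $k$ letters, then $|\Phi(x,t)-\Phi(x',t)|\le C\vartheta^{2k}$, by \eqref{Pi} and the comparison of conditional laws.

For $\eps\le1$, let $\Phi_\eps$ be the convolution of $\Phi$ in $t$ with a standard mollifier supported in $[0,\eps]$. It satisfies \eqref{harm}, and $|\Phi_\eps-\Phi|\le C\eps^\eta$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put $W(x,t)=\chi(t)\Phi_\eps(x,t)$ and
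\[
\Psi(x,t)=W(x,t)-\sum_ap(a|x)W(xa,t+r(xa)).
\]
For $l\le5$ and $x,x'$ as above,
\[
|\partial_t^l\Psi(x,t)-\partial_t^l\Psi(x',t)|\le C\eps^{-6}\vartheta^{2k}.
\]
Moreover $\Psi=0$ for $t\ge0$. For $t<-1$, \eqref{harm} gives $\Psi(x,t)=\sum_ap(a|x)((1-\chi)\Phi_\eps)(xa,t+r(xa))$, where only letters with $r(xa)>|t|-1$ contribute. So by \eqref{tails}, $|\partial_t^l\Psi|\le C_B\eps^{-6}\langle t\rangle^{-2B}$ for every $B$. Taking the geometric mean of the two bounds, we get $\|\partial_t^l\Psi(\cdot,t)\|_\cB\le C_B\eps^{-6}\langle t\rangle^{-B}$. Hence the Fourier transform $\hat\Psi(b)=\int e^{-ibt}\Psi(\cdot,t)\,dt$ satisfies
\[
\|\hat\Psi^{(k)}(b)\|_\cB\le C_k\eps^{-6}\langle b\rangle^{-5}\qquad(k\ge0).
\]

Now $W$ is a bounded smooth function from $\R$ to $\cB$, and $(I-P_b)\hat W=\hat\Psi$ as $\cB$-valued tempered distributions. By Lemma \ref{res} we may multiply this identity by ${\mathcal R}$. So the Fourier transform of $\partial_tW$ is ${\mathcal R}\hat\Psi$. All derivatives of this function are integrable, and therefore
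\[
\|\partial_tW(\cdot,t)\|_\cB\le C_k\eps^{-6}|t|^{-k}\qquad(k\ge0).
\]
Thus $\Phi_\eps(\cdot,t)$ converges in $\cB$ as $t\to-\infty$. By \eqref{harm} the limit is fixed by $P_0$, so it is a constant. To identify it, note that the invariance of $\nu$ gives, for $t\le0$,
\[
\nu(K_T)=\frac1{\mm(r)}\int\!\!\int_0^{r(x)}\Phi(x,t+u)\,du\,\mm^-(dx),
\]
where $r(x)$ is the length of the last completed excursion. The same formula holds for $\Phi_\eps$, so the constant is $\nu(K_T)$. We have proved that, for $t\le-1$ and $k\geq2$,
\[
|\Phi(x,t)-\nu(K_T)|\le C\eps^\eta+C_k\eps^{-6}|t|^{1-k}.
\]
Taking $\eps=|t|^{-2/\eta}$ and $k$ large gives \eqref{memory}.

\medskip
\noindent{\bf Conclusion.}
On $(\Sigma,\mm)$, let $\cG_j$ be generated by $(\omega_i)_{i<j}$, and put $t_j=\lceil r_j\rceil$ and $Z_i=\Pi(\omega,i)$. Let $Z_i^j$ be the value of $Z_i$ when all letters of index at least $j$ are replaced by $a_*$. We use the distance $d^\eta$. Condition (A1) follows from \eqref{tails}, and (A2) from \eqref{Pi}. Finally,
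\[
Z_{t_j+g+i}=\Pi(\sigma^j\omega,i-t)\qquad\text{with }t=r_j-t_j-g\le-g,
\]
and $t$ is $\cG_j$-measurable. So \eqref{memory} gives (A3) with $\beta=1/3$. Theorem \ref{crit} applies. \hfill$\square$

\subsection{Proof of Corollary \ref{Lorentz}}

Young \cite{Y98} constructed for the collision map a set $\Lambda$ with hyperbolic product structure, and a Markov return map to $\Lambda$ with exponential tails. Its quotient along stable curves is Gibbs--Markov with full branches. Let $(\Sigma,\mm)$ be the natural extension of the quotient, so that (F1) holds. Let $\pi$ be the coding map, and let $r$ be the total flight time until the return. Then $r$ has an exponential moment, since the horizon is finite.

The collision map contracts stable curves, and its inverse contracts unstable curves, exponentially in the number of collisions. The free flight is uniformly $1/2$-H\"older along these curves. So if $\omega$ and $\omega'$ agree on $[-k,k]$, all their collision points and collision times up to the return differ by $O(\theta^k)$. This gives (F2) and (F3), first on a set of full measure and then on $\Sigma$ by continuous extension. See \cite{BBM} for a detailed account of this model of the flow.

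It remains to check \eqref{NL}. The point $\pi(xy)$ is the intersection of an unstable curve determined by $x$ and a stable curve determined by $y$. By \cite[Lemma 6.40]{CM}, up to a fixed nonzero factor, $\Delta$ is the signed area of the quadrilateral bounded by the curves of $x,x',y,y'$, for the invariant area form of the collision map. The normalized area is the projection of the invariant measure of the tower. It therefore dominates a multiple of $\pi_*\mm$. In particular, single curves have measure zero.

Let $I$ be the set of pasts whose curve lies between those of $x$ and $x'$. With positive probability $\mm^-(I)>0$. Fix such $x,x'$, and fix $y'$. When $y$ moves from $y_1$ to $y_2$, the change in $\Delta$ is the area of the quadrilateral determined by $x,x',y_1,y_2$. Since $\mm\ge c\,\mm^-\otimes\mm^+$, this area is at least
\[
c\,\mm^-(I)\;\mm^+\{y:\text{the curve of $y$ lies between those of $y_1$ and $y_2$}\}.
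\]
So the conditional law of $\Delta$ has a bounded density, and \eqref{NL} holds. \hfill$\square$

\subsection{Proof of Proposition \ref{example}}

Conditions (F1) and (F2) are immediate. If $\omega$ and $\omega'$ agree on $[-k,k]$ with $k\ge1$, the paths $\pi\omega$ and $\pi\omega'$ agree on $[1-k,r(\omega)+k]$. This gives (F3). Next,
\[
\Delta=(\xi_{-1}-\xi_{-1}')(2^{-\ell_0}-2^{-\ell_0'}).
\]
Let $2^k\le|b|<2^{k+1}$. The event $\{\xi_{-1}\ne\xi_{-1}',\ \ell_0=k,\ \ell_0'=k+1\}$ has probability at least $ce^{-2\sqrt k}$, and on it $1/2\le|b\Delta|<1$. So \eqref{NL} holds, and Theorem \ref{flow} gives both concentration inequalities.

\medskip
\noindent{\bf Item a).} Let $\varphi(z)=z(0)-\int z(0)\,d\nu$, and note that $\int z(0)\,d\nu<1$. If $z=\phi_u\pi\omega$ with $1\le u\le2$ and $H_0>n+2$, then $z(i)=1$ for $0\le i<n$. This event has measure at least $ce^{-n^\gamma}$.

\medskip
\noindent{\bf Item b).} Let $k=\lceil4(\log n)^2\rceil$ and $\varphi_k(z)=\cos(2^{k+1}\pi z(0))$, where $\pi$ now denotes the number. The law of $z(0)$ is absolutely continuous, so ${\rm Var}_\nu(\varphi_k)\to1/2$. If all excursions meeting $[0,n]$ have $\ell\le k$, their endpoints differ by multiples of $2^{-k}$, and then $\varphi_k\circ\phi_n=\varphi_k$. The opposite event has probability at most $Cn\sqrt k\,e^{-\sqrt k}$, which tends to $0$. Hence ${\rm cov}_\nu(\varphi_k,\varphi_k\circ\phi_n)\to1/2$, while $\|\varphi_k\|_{\rm Lip}\le C2^k$. \hfill$\square$

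\end{document}
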